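\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\SC}{\mathscr{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sn}{\mathsf{s}}
\newcommand{\rn}{\mathsf{r}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\CalO}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\fac}{fac}
\DeclareMathOperator{\dist}{dist}

\title{Equivalence of Manifold Widths and Entropy Numbers for Convex Sets\\
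and Implications for Phase Transitions and Entropy Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare two ways of describing the elements of a compact convex subset $\SC$ of a Banach space: by $n$ bits, and by $n$ real parameters with a continuous encoder and decoder. The optimal errors are the entropy number $e_n(\SC)$ and the manifold width $\delta_n(\SC)$. We prove that in every Banach space and for every $t>1$,
\[
  e_n(\SC)\asymp n^{-t}\quad\Longleftrightarrow\quad \delta_n(\SC)\asymp n^{-t}. \tag{$\ast$}
\]
The same holds for upper bounds alone, and for rates with logarithmic factors. In $L^q$, the equivalence holds for all $t>\max\{1/2,\,1-1/q\}$. This threshold is sharp for every $1\le q\le\infty$.

In this range, the power-exponential Hausdorff and Minkowski dimensions of $\SC$ therefore coincide with a topological dimension. Moreover, the optimal compression rate marks a phase transition for all continuous approximation methods, with no assumption on the size or precision of their parameters. Every slower rate is attained on all of $\SC$, and faster rates are attained only on a meager set.

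The proof rests on a version of Pisier's regular $M$-ellipsoid theorem for operators. For $t>1$, an operator between Banach spaces has entropy numbers $\CalO(n^{-t})$ if and only if it factors through a Hilbert space so that the Gelfand numbers of the first factor and the Kolmogorov numbers of the second are $\CalO(n^{-t/2})$. As a consequence, for $0<p<1$ the entropy numbers of an operator are $p$-summable if and only if those of its adjoint are, with no condition on the spaces.
\end{abstract}

\section{Introduction, main results, and applications}

The topological, Hausdorff, and Minkowski dimensions of a convex body in a Euclidean space are all equal. The convex sets studied in approximation theory, such as unit balls of smoothness spaces, are infinite-dimensional, and their covering numbers typically grow like $\exp(\eps^{-s})$. Matt, Riegler, and Voigtlaender \cite{MRV} recently showed that on this \emph{power-exponential} scale, the Hausdorff dimension of a compact convex set still equals its lower Minkowski dimension. This paper concerns the third notion, the topological dimension.

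The question has a concrete meaning. With $n$ bits, the elements of such a set can be described up to an error of roughly $n^{-t^*}$, where $t^*=1/s$. Approximation methods use $n$ \emph{real} parameters instead, and one would like to know that $n^{-t^*}$ is the right benchmark for them too. Some hypothesis is needed, since one real number can store arbitrarily many bits.

The hypothesis in \cite{MRV}, called controlled complexity, is a covering number bound for the approximating sets. In effect, it says that the parameters can be rounded to few bits. The classical hypothesis of DeVore, Howard, and Micchelli \cite{DHM} is only that encoding and decoding are continuous. This gives no control over rounding, and for general sets it is unrelated to entropy: a Cantor set with arbitrarily large covering numbers is described exactly by one continuous parameter.

We show that for convex sets, $n$ continuous parameters and $n$ bits give the same order of accuracy as soon as the rate exceeds an explicit threshold. This has two implications:
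\begin{itemize}
\item The topological dimension of a convex set agrees with its Hausdorff and Minkowski dimensions whenever the Minkowski dimension exists and lies in $(0,1)$. In Hilbert spaces, the range is $(0,2)$.
\item The rate $t^*$ is the location of a phase transition for all continuous methods. This includes neural networks with continuously selected weights, whatever their depth, weight magnitude, or continuous activation function.
\end{itemize}
Both follow from a structure theorem for operators with rapidly decaying entropy numbers, which also answers the duality question for such operators.

We give the definitions in Section~\ref{sub:defs} and the main results in Section~\ref{sub:main}. Sections~\ref{sub:phase} and~\ref{sub:impl} contain the applications, and Section~\ref{sub:related} discusses earlier work.

\subsection{Entropy numbers, manifold widths, and rates}\label{sub:defs}

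All spaces are real. Let $K$ be a non-empty bounded subset of a Banach space $X$, and let $n\in\N_0$. An \emph{$n$-bit codec} is a pair of maps $E:K\to\{0,1\}^n$ and $D:\{0,1\}^n\to X$. A \emph{continuous codec with $n$ parameters} is a pair of continuous maps $E:K\to\R^n$ and $D:\R^n\to X$. The \emph{error} of a codec is
\[
  \sup_{x\in K}\|x-D(E(x))\|.
\]
The \emph{entropy number} $e_n(K)$ is the infimum of the errors of all $n$-bit codecs. The \emph{manifold width} $\delta_n(K)$ is the infimum of the errors of all continuous codecs with $n$ parameters.

The power-exponential Minkowski dimension of a compact set, as used in \cite{Klo,MRV}, can be written as
\[
  \dim_{\mathrm M,\exp}(K)=\lim_{\eps\downarrow0}\frac{\ln\min\{n\in\N: e_n(K)\le\eps\}}{\ln(1/\eps)},
\]
if the limit exists. We define the \emph{power-exponential topological dimension} $\dim_{\mathrm T,\exp}(K)$ by the same formula, with $\delta_n$ in place of $e_n$. For $0<r<\infty$, these dimensions equal $1/r$ precisely if $e_n(K)=n^{-r+o(1)}$ and $\delta_n(K)=n^{-r+o(1)}$, respectively. We write $\dim_{\mathrm H,\exp}$ for the Hausdorff dimension with respect to the gauge functions $\eps\mapsto\exp(-\eps^{-s})$.

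\begin{definition}\label{def:rate}
A function $\omega:[1,\infty)\to(0,\infty)$ is a \emph{rate of order $t>0$} if there are $C_0\ge1$ and $t'\ge t$ such that
\begin{equation}\label{eq:rate}
  C_0^{-1}\lambda^{-t'}\le\frac{\omega(\lambda x)}{\omega(x)}\le C_0\,\lambda^{-t}
  \qquad\text{for all }x,\lambda\ge1.
\end{equation}
\end{definition}

For example, $x^{-r}(\ln(ex))^{\nu}$ with $\nu\in\R$ is a rate of every order $t\in(0,r)$.

\subsection{Main results}\label{sub:main}

For $1\le q\le\infty$, set
\[
  \tau_q:=\max\Bigl\{\frac12,\,1-\frac1q\Bigr\}.
\]
The notation $X\subseteq L^q$ means that $X$ is isometric to a closed subspace of $L^q(\mu)$ for some measure $\mu$. Every Banach space embeds isometrically into an $\ell^\infty$ space. Hence \emph{the case $q=\infty$, with $\tau_\infty=1$, covers all Banach spaces}.

\begin{theorem}\label{thm:main}
Let $1\le q\le\infty$ and $\tau_q<t\le t'<\infty$. There is a constant $C=C(q,t,t')$ with the following property. For every $X\subseteq L^q$, every non-empty compact convex set $\SC\subseteq X$, and every $n\in\N$,
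\begin{align*}
  e_{n-1}(\SC)&\le C\,\sup_{k\in\N}\ \min\bigl\{(k/n)^{t},(k/n)^{t'}\bigr\}\,\delta_{k-1}(\SC),\\
  \delta_{n-1}(\SC)&\le C\,\sup_{k\in\N}\ \min\bigl\{(k/n)^{t},(k/n)^{t'}\bigr\}\,e_{k-1}(\SC).
\end{align*}
\end{theorem}

\begin{proof}
See Section~\ref{sub:proofmain}.
\end{proof}

No logarithmic factors are lost in these inequalities, so exact orders of decay pass from one sequence to the other.

\begin{corollary}\label{cor:orders}
Let $\SC\subseteq X\subseteq L^q$ be non-empty, compact, and convex, and let $\omega$ be a rate of order larger than $\tau_q$.
\begin{enumerate}[label=(\roman*)]
\item We have $e_n(\SC)=\CalO(\omega(n))$ if and only if $\delta_n(\SC)=\CalO(\omega(n))$.
\item We have $e_n(\SC)\asymp\omega(n)$ if and only if $\delta_n(\SC)\asymp\omega(n)$.
\item If one of $\dim_{\mathrm T,\exp}(\SC)$ and $\dim_{\mathrm M,\exp}(\SC)$ exists and lies in $(0,1/\tau_q)$, then both exist, and
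\[
  \dim_{\mathrm T,\exp}(\SC)=\dim_{\mathrm H,\exp}(\SC)=\dim_{\mathrm M,\exp}(\SC).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
See Appendix~\ref{app:orders}.
\end{proof}

The threshold cannot be lowered. At the rate $n^{-\tau_q}$, manifold widths give no upper bound on the entropy at all.

\begin{proposition}\label{prop:sharp}
Let $1\le q\le\infty$ and let $(\eps_n)$ be a positive null sequence. There is a compact, symmetric, convex set $\SC\subseteq L^q([0,1])$ with $\delta_n(\SC)=\CalO(n^{-\tau_q})$ and $e_n(\SC)\ge\eps_n$ for all large $n$.
\end{proposition}

\begin{proof}
See Appendix~\ref{app:sharp}.
\end{proof}

The second main result is the structure theorem behind Theorem~\ref{thm:main}. For a bounded linear operator $T:Y\to X$, put $e_n(T):=e_n(TB_Y)$, where $B_Y$ is the closed unit ball. The \emph{Gelfand} and \emph{Kolmogorov numbers} of $T$ are
\[
  c_n(T):=\inf_{\operatorname{codim}Y_0\le n}\|T|_{Y_0}\|,
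  \qquad
  d_n(T):=\inf_{\dim X_0\le n}\ \sup_{y\in B_Y}\dist(Ty,X_0),
\]
where $Y_0\subseteq Y$ and $X_0\subseteq X$ are closed subspaces.

\begin{theorem}\label{thm:factor}
Let $\omega_1,\omega_2$ be rates of order larger than $1/2$, and let $\omega=\omega_1\omega_2$. For a bounded linear operator $T:Y\to X$ between arbitrary Banach spaces, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $e_n(T)=\CalO(\omega(n))$.
\item There are a Hilbert space $H$ and operators $u:Y\to H$ and $v:H\to X$ such that
\[
  T=vu,\qquad c_n(u)=\CalO(\omega_1(n)),\qquad d_n(v)=\CalO(\omega_2(n)).
\]
\item $e_n(T^*)=\CalO(\omega(n))$.
\end{enumerate}
\end{theorem}

\begin{proof}
See Section~\ref{sub:prooffactor}.
\end{proof}

The theorem applies to every rate $\omega$ of order larger than $1$, by taking $\omega_1=\omega_2=\sqrt\omega$. Condition~(ii) prov	ides $n$ linear functionals and an $n$-dimensional subspace $X_0$ such that $\dist(Ty,X_0)=\CalO(\omega(n))$ for all $y\in B_Y$ on which the functionals vanish. So the entropy rate is always reached by a method with two stages: recovery from linear measurements, followed by approximation of the residual from a fixed subspace.

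\begin{remark}
Proposition~\ref{prop:sharp} concerns the first inequality in Theorem~\ref{thm:main}. We do not claim that the threshold is needed for the second inequality, or for the equivalence of (i) and (iii) in Theorem~\ref{thm:factor}. Unlike \cite{MRV}, we do not treat quasi-Banach spaces.
\end{remark}

\subsection{Consequences regarding phase transitions for continuous methods}\label{sub:phase}

A \emph{continuous codec sequence} for $\SC$ consists of one continuous codec $(E_n,D_n)$ with $n$ parameters for each $n\in\N$. It \emph{recovers $x\in\SC$ at rate $t$} if $\|x-D_n(E_n(x))\|=\CalO(n^{-t})$. The optimal compression rate of $\SC$, defined in terms of bits, is
\[
  t^*:=\sup\{t\ge0: e_n(\SC)=\CalO(n^{-t})\}.
\]

\begin{theorem}\label{thm:phase}
Let $\SC\subseteq X\subseteq L^q$ be non-empty, compact, and convex, with $t^*>\tau_q$.
\begin{enumerate}[label=(\roman*)]
\item \emph{(Rates below $t^*$ are attained uniformly.)} There is a continuous codec sequence whose errors are $\CalO(n^{-t})$ for every $t<t^*$.
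\item \emph{(Rates above $t^*$ are exceptional.)} For every continuous codec sequence, the elements that it recovers at some rate $t>t^*$ form a meager subset of $\SC$.
\item \emph{(Category cannot be replaced by measure.)} For every Borel probability measure $\mu$ on $\SC$, some continuous codec sequence recovers $\mu$-almost every element at every rate.
\end{enumerate}
\end{theorem}

\begin{proof}
See Appendix~\ref{app:phase}.
\end{proof}

The transition thus occurs at the same rate as the one for bits in \cite{GKV,MRV}, although by part~(iii) no critical measure can detect it.

For an example, let $\Omega\subseteq\R^d$ be a bounded domain and $X=L^2(\Omega)$. Let $D_n$ be the realization map of any network architecture with $n$ weights and a continuous activation function. Let $\SC$ be any compact convex class with $t^*>1/2$. If these networks approximate $\SC$ at a rate above $t^*$, then their weights cannot be chosen continuously as functions of the target. For smoothness classes, this feature of ``superconvergence'' was observed by Yarotsky \cite{Yar}.

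\subsection{Implications for entropy duality and for function spaces}\label{sub:impl}

\begin{corollary}\label{cor:dual}
Let $0<p<1$, and let $T$ be a bounded linear operator between arbitrary Banach spaces. Then $(e_n(T))_n\in\ell^p$ if and only if $(e_n(T^*))_n\in\ell^p$.
\end{corollary}

\begin{proof}
See Appendix~\ref{app:dual}.
\end{proof}

Corollary~\ref{cor:orders} converts known entropy estimates into estimates for manifold widths. Consider the unit ball $\SC$ of the periodic Sobolev space $\mathbf W^r_2(\mathbb T^d)$ of dominating mixed smoothness, with $d\ge2$, as a subset of $L^\infty$. The order of its entropy numbers was determined only recently, by Bilyk, Neumayer, and Ullrich \cite{BNU}. Their result and part~(ii) of the corollary give
\[
  \delta_n(\SC)\asymp e_n(\SC)\asymp n^{-r}(\ln(en))^{(d-1)r+1/2}\qquad\text{for }r>1.
\]

\subsection{Related work}\label{sub:related}

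\subsubsection{Phase transitions and dimensions of convex sets}

Grohs, Klotz, and Voigtlaender \cite{GKV} found the phase transition for lossy compression of Sobolev and Besov balls in $L^2$. The paper \cite{MRV} extends it to general convex sets, among others, and to all approximating families of controlled complexity. We use one result from there: a non-empty closed, bounded, convex subset of a Banach space has power-exponential Hausdorff dimension equal to its lower power-exponential Minkowski dimension. It enters only in Corollary~\ref{cor:orders}(iii).

\subsubsection{Manifold widths and entropy}

Manifold widths were introduced in \cite{DHM}, and Math\'e \cite{Mat} studied their operator versions as $s$-numbers. Lower bounds for them have been proved class by class, using the Borsuk--Ulam theorem. See \cite{DHM,DKLT}, and Siegel \cite{Sie} for the full range of Sobolev and Besov balls.

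Carl's inequality \cite{Car} bounds entropy numbers in terms of Kolmogorov or Gelfand numbers. Cohen, DeVore, Petrova, and Wojtaszczyk \cite{CDPW} point out that it fails for manifold widths of general compact sets. They restore it by requiring encoder and decoder to be uniformly Lipschitz. They also prove a converse in Hilbert spaces, which contains the case $q=2$ of the second inequality in Theorem~\ref{thm:main}.

The first inequality in Theorem~\ref{thm:main} is a Carl inequality for manifold widths, with no Lipschitz condition. We know of no earlier result of this kind for general convex sets. The example in Proposition~\ref{prop:sharp} uses the known fact that the topological widths of $\ell^1$ balls in $\ell^q$ admit bounds independent of the ambient dimension; see e.g.\ \cite{Tsu}.

\subsubsection{Ellipsoids in the local theory of Banach spaces}

Milman \cite{Mil} showed that every symmetric convex body in $\R^N$ has an ellipsoid with the same covering behavior, up to factors exponential in $N$. Pisier \cite[Chapter~7]{Pis89} proved a regular version: for $\beta>1/2$, the identity of any $N$-dimensional normed space factors as $vu$ through $\ell_2^N$ with $c_n(u),d_n(v)\le C_\beta(N/n)^\beta$. Our Proposition~\ref{prop:general} extends this from identities to arbitrary operators, with no reference to the dimension.

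We borrow three ideas from this field. Our variational argument descends from Lewis' determinant maximization \cite{Lew79}. The removal of $K$-convexity constants by interpolation is modeled on Pisier's proof. The estimates in $L^q$ follow Bourgain, Lindenstrauss, and Milman \cite{BLM}. The main new ingredient is Proposition~\ref{prop:lewis}. It optimizes on both sides of the operator simultaneously, using a potential that is sensitive to one prescribed scale.

\subsubsection{Duality of entropy numbers}

Pietsch's duality conjecture asserts that $e_{Cn}(T^*)\le C\,e_n(T)$ for a universal constant $C$. It holds if one of the two spaces is a Hilbert space \cite{AMS}, and with a space-dependent constant if one of them is $K$-convex \cite{AMST}. Duality for $\ell^p$ norms of entropy numbers was obtained earlier under geometric assumptions such as uniform convexity \cite{BPST}. Counterexamples to the general conjecture were announced in September 2026 \cite{OAI}. Theorem~\ref{thm:factor} and Corollary~\ref{cor:dual} show that orders of decay faster than $n^{-1}$ are nevertheless exactly self-dual in all Banach spaces.

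\subsection{Notation}

We write $\N=\{1,2,\dots\}$ and $\N_0=\N\cup\{0\}$. A \emph{Euclidean space} is a finite-dimensional Hilbert space, with norm $|\cdot|$. Singular values are indexed from zero, $\sigma_0\ge\sigma_1\ge\cdots$, and $\|\cdot\|_{S_q}$ is the Schatten norm. If $Y$ is finite-dimensional, we put $\delta_n(T):=\delta_n(TB_Y)$. Then $e_0(T)=\delta_0(T)=c_0(T)=d_0(T)=\|T\|$.

The letter $\sn$ always stands for one of the two symbols $e$ and $\delta$. For a rate $\omega$ and any sequence $\rn=(\rn_n)$ of the kinds above, we write
\[
  \|T\|_{\rn,\omega}:=\sup_{n\in\N_0}\frac{\rn_n(T)}{\omega(n+1)},
\]
and similarly for sets. By \eqref{eq:rate} and monotonicity, it suffices to bound this quotient for even $n$.

The constants implied by $\lesssim$ depend on a rate only through $C_0,t,t'$ in \eqref{eq:rate}. They may also depend on $q$ and on auxiliary exponents. They never depend on dimensions, and they depend on the spaces only where we say so.

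\subsection{Structure of the remainder of the paper}

Section~\ref{sec:fact} constructs factorizations for finite-dimensional operators, with bounds that involve $K$-convexity constants. Section~\ref{sec:general} removes these constants and proves Theorems~\ref{thm:main} and~\ref{thm:factor}. The other statements from the introduction are proved in Appendix~\ref{app:intro}, and two elementary lemmas in Appendix~\ref{app:standard}.

\section{Existence of Euclidean factorizations}\label{sec:fact}

The idea is to test an operator $T:Y\to X$ by composing it with maps $a:H\to Y$ and $b:X\to H$, where $H$ is Euclidean. On $H$, both entropy numbers and manifold widths dominate singular values, up to a constant. So a bound on either $e_n(T)$ or $\delta_n(T)$ forces the singular values of $bTa$ to decay. We then choose $a$ and $b$ to make these singular values as large as possible, and read off a factorization of $T$ from the first-order conditions.

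All spaces in this section are finite-dimensional, except in Lemma~\ref{lem:basic} and in (F1) below.

\subsection{Tools}

\begin{lemma}\label{lem:basic}
Let $K,K'$ be non-empty compact convex subsets of a Banach space $X$, and let $n,m\in\N_0$.
\begin{enumerate}[label=(\alph*)]
\item If $K\subseteq K'+\eps B_X$ with $\eps\ge0$, then $\sn_n(K)\le\sn_n(K')+\eps$.
\item We have $\sn_{n+m}(K+K')\le\sn_n(K)+\sn_m(K')$.
\item If $\dim X<\infty$ and $S:X\to Z$ is linear, then $\sn_{n+m}(SK)\le\sn_m(S)\,\sn_n(K)$.
\item Let $\sn_n^\circ(K)$ be the infimum, over the encoders $E$ admitted in the definition of $\sn_n(K)$, of $\sup\{\|x-x'\|:E(x)=E(x')\}$. Then $\sn_n(K)\le\sn_n^\circ(K)\le2\,\sn_n(K)$.
\item If $T$ has finite-dimensional domain, then $\delta_n(T)\le d_n(T)$ and $\delta_n(T)\le2\,c_n(T)$.
\item If $M$ acts between Euclidean spaces, then $\sigma_n(M)\le2\,\sn_n(M)$.
\end{enumerate}
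\end{lemma}

The proof is in Appendix~\ref{app:standard}. By (d), replacing $X$ with a subspace containing $K$ increases $\sn_n(K)$ by a factor of at most $2$. Concatenating two encoders, we also obtain the following from (d). If three norms on a finite-dimensional space satisfy $\|x\|\le C\|x\|_{(0)}^{1-\theta}\|x\|_{(1)}^{\theta}$, then
\begin{equation}\label{eq:interp}
  \sn_{n+m}(K,\|\cdot\|)\le2C\,\sn_n(K,\|\cdot\|_{(0)})^{1-\theta}\,\sn_m(K,\|\cdot\|_{(1)})^{\theta}.
\end{equation}
The next lemma is also proved in Appendix~\ref{app:standard}.

\begin{lemma}\label{lem:sum}
Let $\rn\in\{e,\delta,c,d\}$ and $\beta\ge0$, and let $\omega$ be a rate of order $t>\beta$. Let $S=\sum_{j\ge0}S_j$ be a finite sum of operators with $\rank S_j\le3\cdot2^j$ and
\[
  \rn_m(S_j)\le\omega(2^j)\Bigl(\frac{2^j}{m+1}\Bigr)^{\beta}\qquad\text{for }0\le m\le2^j.
\]
Then $\|S\|_{\rn,\omega}\lesssim1$.
\end{lemma}

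Let $H$ be Euclidean, and let $g$ be a standard Gaussian vector in $H$. For $v:H\to X$ and $u:Y\to H$, put
\[
  \ell(v):=\bigl(\mathbb E\|vg\|^2\bigr)^{1/2},\qquad
  \ell^*(u):=\sup\{\tr(ua): a:H\to Y,\ \ell(a)\le1\}.
\]
We have $\|v\|\le\ell(v)$ and $\ell(vS)\le\ell(v)\|S\|$. Let $K(X)$ denote the Gaussian $K$-convexity constant of $X$; it does not increase on passing to subspaces. We use the following published results.

\begin{enumerate}[label=(F\arabic*)]
\item For $\rn\in\{e,c,d\}$, we have $\rn_{n+m}(S+T)\le\rn_n(S)+\rn_m(T)$ and $\rn_{n+m}(ST)\le\rn_n(S)\rn_m(T)$. Moreover, $c_n(T)=d_n(T^*)$, and $d_n(T)=c_n(T^*)$ for compact $T$ \cite[Chapters~11, 12]{Pie}. Carl's inequality \cite{Car} states that for $\nu>0$,
\[
  \max_{k\le n}\,(k+1)^\nu e_k(T)\le C_\nu\max_{k\le n}\,(k+1)^\nu c_k(T),
\]
and likewise with $d_k$. Taking $\nu=t'$ and using Lemma~\ref{lem:basic}(e), we get for every rate $\omega$
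\begin{equation}\label{eq:carl}
  \|T\|_{\sn,\omega}\lesssim\min\{\|T\|_{c,\omega},\|T\|_{d,\omega}\}.
\end{equation}

\item For $v:H\to X$, we have $d_m(v)=c_m(v^*)\lesssim\ell(v)/\sqrt{m+1}$; see \cite{PT} or \cite[Chapter~5]{Pis89}. By \eqref{eq:carl}, the same bound holds for $\sn_m(v)$ and $\sn_m(v^*)$.

\item For $u:Y\to H$, we have $\ell(u^*)\le K(Y)\,\ell^*(u)$. Every $k$-dimensional normed space $V$ admits an isomorphism $J:\ell_2^k\to V$ with $\ell(J)=\ell^*(J^{-1})=\sqrt k$ \cite[Chapter~3]{Pis89}.

\item Let $1\le q<\infty$. Every $k$-dimensional subspace of an $L^q$ space is isometric to a subspace of $L^q(\rho)$, for some probability measure $\rho$, that has an $L^2(\rho)$-orthonormal basis $f_1,\dots,f_k$ with $\sum_if_i^2\equiv k$ \cite{Lew78}. Moreover, if $v:H\to L^q$ is given by $vh=\langle h,F(\cdot)\rangle$, then $\ell(v)\asymp\bigl\||F|\bigr\|_q$, by the equivalence of Gaussian moments.

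\item Let $Z$ be a normed space that also carries a Euclidean norm $|\cdot|$, and let $0<\theta<1$. There is a norm $\|\cdot\|_\theta$ on the same vector space such that the resulting space $Z_\theta$ satisfies
\[
  K(Z_\theta)\le C_\theta,\qquad
  \|z\|_\theta\le C_\theta\|z\|_Z^{1-\theta}|z|^\theta,\qquad
  B_{Z_\theta}\subseteq C_\theta\bigl(\lambda^\theta B_Z+\lambda^{\theta-1}B_{|\cdot|}\bigr)
\]
for all $\lambda>0$, where $C_\theta$ depends only on $\theta$.
\end{enumerate}

For (F5), take the real interpolation space $(Z,|\cdot|)_{\theta,p}$ with $1/p=1-\theta/2$. The last two properties are basic to the real method. The map $(z_i)\mapsto\sum_i\pm z_i$ with random signs is a contraction $\ell^1(Z)\to L^1(Z)$ and $\ell^2(|\cdot|)\to L^2(|\cdot|)$. Interpolating \cite[Section~1.18]{Tri} shows that $Z_\theta$ has type $p>1$, with a constant depending only on $\theta$. Pisier's theorem \cite{Pis82} then bounds $K(Z_\theta)$ in terms of $\theta$.

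\subsection{Three classes of target spaces}

We treat three settings simultaneously. Each specifies a class of spaces $X$, an exponent $\alpha$, a norm $\nn$ for operators from Euclidean spaces into $X$, and a sequence $\rn$:
\[
\begin{array}{c|l|c|c|c}
 & \text{target space} & \alpha & \nn(v) & \rn_m\\ \hline
\text{(A)} & K(X)\le\kappa & 1/2 & \ell(v) & d_m\\
\text{(B)} & X\subseteq L^q,\ 1\le q\le2 & 0 & \|v\| & d_m\\
\text{(C)} & X\subseteq L^q,\ 2<q<\infty & 1/2-1/q & \sup\{\ell(vA):\|A\|_{S_q}\le1\} & \max\{e_m,\delta_m\}
\end{array}
\]
In (C), the supremum runs over operators $A$ from any Euclidean space into the domain of $v$. In (A), implied constants may depend on $\kappa$.

In each setting, $\nn(vS)\le\nn(v)\|S\|$ for all operators $S$ between Euclidean spaces, and $\nn(v)=\|v\|$ if $v$ has rank one. For $b:X\to H$, we put
\[
  \nn^*(b):=\sup\{\tr(bv): v:H\to X,\ \nn(v)\le1\},
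\]
so that $\|b\|\le\nn^*(b)$. The geometry of $X$ enters only through the following lemma.

\begin{lemma}\label{lem:target}
In each of the three settings, the following hold.
\begin{enumerate}[label=(\roman*)]
\item Let $\beta>\alpha$, $N\in\N$, and $v:H\to X$ with $\dim H\le N$. Then
\[
  \rn_m(v)\lesssim N^{-\alpha}\Bigl(\frac N{m+1}\Bigr)^\beta\,\nn(v)\qquad\text{for }0\le m<N.
\]
\item Let $k\in\N$, and let $V\subseteq X$ be a subspace of dimension $4k$. There is an isomorphism $J$ from a Euclidean space onto $V$ with $\nn(J)\lesssim k^\alpha$ and $\sn_k(J^{-1})\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Setting (A).} Part (i) follows from (F2). For (ii), take $J$ from (F3). Then $\ell(J)=2\sqrt k$ and $\ell((J^{-1})^*)\le2\kappa\sqrt k$, so (F2) gives $\sn_k(J^{-1})\lesssim1$.

\smallskip
\emph{Setting (B).} Part (i) is trivial. For (ii), represent $V$ as in (F4), and write $V_r$ for $V$ with the norm of $L^r(\rho)$. Let $J:V_2\to V_q$ be the identity; then $\|J\|\le1$. On $V$ we have $\|f\|_\infty\le2\sqrt k\,\|f\|_2$ and $\|f\|_2^2\le\|f\|_1\|f\|_\infty$. Hence $\|J^{-1}\|\le2\sqrt k$.

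By (F2) and (F4), we have $\sn_m(\mathrm{id}:V_2\to V_4)\lesssim\sqrt{k/m}$ for $m\in\N$. Thus
\[
  \sn_{2m}(\mathrm{id}:V_q\to V_4)\lesssim\sqrt{k/m}\;\sn_m(J^{-1}).
\]
H\"older's inequality gives $\|f\|_2\le\|f\|_1^{1/3}\|f\|_4^{2/3}\le\|f\|_q^{1/3}\|f\|_4^{2/3}$. So \eqref{eq:interp}, with $n=0$, yields
\[
  \sn_{2m}(J^{-1})\lesssim(k/m)^{1/3}\,\sn_m(J^{-1})^{2/3}.
\]
The numbers $x_m:=(m/k)\,\sn_m(J^{-1})$ therefore satisfy $x_1\le2$ and $x_{2m}\lesssim x_m^{2/3}$. It follows that $x_m\lesssim1$ whenever $m$ is a power of two. Choosing such an $m$ in $(k/2,k]$ gives $\sn_k(J^{-1})\lesssim1$.

\smallskip
\emph{Setting (C), part (ii).} Let $J:V_2\to V_q$ again be the identity; now $\|J^{-1}\|\le1$. Let $F=(f_1,\dots,f_{4k})$, so that $|F|^2=4k$. By Jensen's inequality in an eigenbasis of $AA^*$,
\[
  |A^*F|^q\le(4k)^{q/2-1}\bigl\langle(AA^*)^{q/2}F,F\bigr\rangle.
\]
The $\rho$-integral of the inner product equals $\|A\|_{S_q}^q$, because the $f_i$ are orthonormal. Thus (F4) gives $\nn(J)\lesssim k^{1/2-1/q}$.

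\smallskip
\emph{Setting (C), part (i).} We may assume $\nn(v)\le1$, $v\ne0$, and $\beta<1/2$. Write $vh=\langle h,F(\cdot)\rangle\in L^q(\mu)$. Taking $A$ to be a multiple of the identity shows that $\Gamma:=\||F|\|_q\lesssim N^{1/q}$. Define the probability measure $d\rho=\Gamma^{-q}|F|^q\,d\mu$, and let
\[
  v_r:H\to L^r(\rho),\qquad v_rh=\bigl\langle h,\Gamma F/|F|\bigr\rangle.
\]
Then $\|v_qh\|=\|vh\|$ for all $h$. For $r<\infty$, (F2) and (F4) give $\sn_m(v_r)\lesssim\Gamma/\sqrt{m+1}$. The Hilbert--Schmidt norm of $v_2$ is $\Gamma$. Hence there is an orthogonal decomposition $H=H'\oplus H''$ with
\[
  \dim H''\le N/2\qquad\text{and}\qquad\|v_2|_{H'}\|\le\Gamma\sqrt{2/N}.
\]
Since $\alpha<\beta<1/2$, there is $r\in(q,\infty)$ with $1/q=(1-2\beta)/2+2\beta/r$. By H\"older's inequality and \eqref{eq:interp},
\[
  \sn_m(v|_{H'})\lesssim\Gamma\,N^{-(1-2\beta)/2}(m+1)^{-\beta}\lesssim N^{\beta-\alpha}(m+1)^{-\beta}
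  \qquad\text{for all }m\in\N_0.
\]
This argument does not require $N$ to be an integer. Repeat it for $v|_{H''}$ with $N/2$ in place of $N$, and so on. We obtain a finite sum $v=\sum_{i\ge0}w_i$ with $\sn_m(w_i)\lesssim(2^{-i}N)^{\beta-\alpha}(m+1)^{-\beta}$.

Given $m$, let $m_i=\lfloor m/(2(i+1)^2)\rfloor$. Then $\sum_im_i\le m$ and $m_i+1\ge(m+1)/(2(i+1)^2)$. As $\beta>\alpha$, we conclude that
\[
  \sn_m(v)\le\sum_i\sn_{m_i}(w_i)\lesssim N^{\beta-\alpha}(m+1)^{-\beta}
\]
for both choices of $\sn$.
\end{proof}

\subsection{A two-sided variational principle}

The following proposition is the key step. It turns a bound on the singular values of all tests $bTa$ into a decomposition of $T$ itself.

\begin{proposition}\label{prop:lewis}
Let $X$ be as in one of the three settings. Let $T:Y\to X$ be invertible, $N=\dim Y$, and $H=\ell_2^N$. Let $\eta$ be a rate of order larger than $2$, and suppose that
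\begin{equation}\label{eq:test}
  \sigma_i(bTa)\le\eta(i+1)\qquad\text{for }0\le i<N
\end{equation}
whenever $a:H\to Y$ and $b:X\to H$ satisfy $\ell(a)\le1$ and $\nn^*(b)\le1$. Then for every $k\in\N$ there are $u:Y\to H$ and $v:H\to X$ with
\[
  \rank(T-vu)<k\qquad\text{and}\qquad\ell^*(u)\,\nn(v)\lesssim k^2\eta(k).
\]
\end{proposition}

\begin{proof}
\emph{Step 1 (The potential).} Let $C_0$ and $t>2$ be as in \eqref{eq:rate} for $\eta$, and put $\gamma:=C_0\,\eta(k)$. Then
\begin{equation}\label{eq:gamma}
  \eta(i)\le\gamma\,(k/i)^t\qquad\text{for }i\ge k.
\end{equation}
Define
\[
  \psi(x):=\frac{\sqrt x}{\sqrt\gamma+\sqrt x}+\frac{\ln x}{N},
  \qquad
  \Psi(M):=\sum_{i=0}^{N-1}\psi(\sigma_i(M)),
\]
with $\psi(0)=-\infty$. We have
\[
  \psi'(x)=\frac{\sqrt\gamma}{2\sqrt x\,(\sqrt\gamma+\sqrt x)^2}+\frac1{Nx}.
\]
Consequently,
\begin{equation}\label{eq:psi}
  x\,\psi'(x)\le\min\bigl\{1,\sqrt{x/\gamma}\bigr\}+\frac1N\quad\text{for }x>0,
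  \qquad
  x\,\psi'(x)^2\ge\frac1{64\gamma}\quad\text{for }0<x\le\gamma.
\end{equation}

Let $(a,b)$ maximize $\Psi(bTa)$ subject to $\ell(a)\le1$ and $\nn^*(b)\le1$. A maximizer exists by compactness. The maximum is finite, so $M:=bTa$ is invertible, and hence so are $a$ and $b$. The constraints and $\Psi$ are invariant under $a\mapsto aU$ and $b\mapsto U'b$ for orthogonal $U,U'$. We may therefore assume that $M=\diag(\sigma_i)$ with $\sigma_0\ge\dots\ge\sigma_{N-1}>0$.

\smallskip
\emph{Step 2 (First-order conditions).} The function $\Psi(M')=\tr\psi((M'^*M')^{1/2})$ is smooth on the invertible matrices. Its derivative at $M$ is $\Delta\mapsto\tr(G\Delta)$, where $G:=\diag(\psi'(\sigma_i))$. Put $\Lambda:=\tr(GM)$. Since both constraint sets are convex, maximality gives
\[
  \tr(GbTa')\le\Lambda\quad\text{if }\ell(a')\le1,
  \qquad
  \tr(Gb'Ta)\le\Lambda\quad\text{if }\nn^*(b')\le1.
\]
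By trace duality, this means
\begin{equation}\label{eq:foc}
  \ell^*(GbT)\le\Lambda\qquad\text{and}\qquad\nn(TaG)\le\Lambda.
\end{equation}
By \eqref{eq:psi}, \eqref{eq:test}, and \eqref{eq:gamma}, and because $t>2$,
\begin{equation}\label{eq:Lambda}
  \Lambda=\sum_{i=0}^{N-1}\sigma_i\,\psi'(\sigma_i)\le1+(k-1)+\sum_{i\ge k}(k/i)^{t/2}\lesssim k.
\end{equation}

\smallskip
\emph{Step 3 (The factorization).} As $a$, $b$, and $T$ are invertible,
\[
  T=Ta\,M^{-1}\,bT=(TaG)\,W\,(GbT),
  \qquad\text{where }W:=\diag\Bigl(\frac1{\sigma_i\,\psi'(\sigma_i)^2}\Bigr).
\]
Let $W'$ be obtained from $W$ by setting the entries with $i<k-1$ to zero. For $i\ge k-1$ we have $\sigma_i\le\gamma$, so $\|W'\|\le64\gamma$ by \eqref{eq:psi}. Put $u:=GbT$ and $v:=TaG\,W'$. Then $\rank(T-vu)\le k-1$, and \eqref{eq:foc} and \eqref{eq:Lambda} give $\ell^*(u)\,\nn(v)\le64\gamma\Lambda^2\lesssim k^2\eta(k)$.
\end{proof}

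\subsection{Factorization on all scales}

Let $X$ be as in one of the three settings. Let $\omega_1$ be a rate of order larger than $1/2$, let $\omega_2$ be a rate of order larger than $\alpha$, and put $\omega=\omega_1\omega_2$. For $T:Y\to X$, define
\[
  \fac(T):=\inf\bigl\{\|u\|_{c,\omega_1}\|v\|_{\rn,\omega_2}\;:\;T=vu,\ u:Y\to H,\ v:H\to X,\ H\text{ Euclidean}\bigr\}.
\]
This is finite, since $T$ has finite rank.

Any factorization can be \emph{compressed} so that $\dim H=\rank T$. Indeed, let $H'$ be the orthogonal complement of $u(Y)\cap\ker v$ in $u(Y)$. Replace $u$ by $P_{H'}u$, where $P_{H'}$ is the orthogonal projection, and replace $v$ by $v|_{H'}$. This increases none of the quantities $c_m(u)$, $\ell(u^*)$, $\rn_m(v)$, and $\nn(v)$.

\begin{proposition}\label{prop:Kconvex}
If $T:Y\to X$ is invertible, then $\fac(T)\lesssim K(Y)\,\|T\|_{\sn,\omega}$.
\end{proposition}

\begin{proof}
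Assume $\|T\|_{\sn,\omega}=1$. Let $N=\dim Y$ and $H=\ell_2^N$.

\smallskip
\emph{Step 1 (Singular values of the tests).} Let $\ell(a)\le1$ and $\nn^*(b)\le1$. We claim that
\begin{equation}\label{eq:sing}
  \sigma_i(bTa)\lesssim(i+1)^{\alpha-3/2}\,\omega(i+1)\qquad\text{for }0\le i<N.
\end{equation}
For $i\le2$, this follows from $\|bTa\|\le\|T\|\le\omega(1)$. By monotonicity, it remains to bound $\sigma:=\sigma_{4k-1}(bTa)$ for $k\in\N$ with $4k\le N$. We may assume $\sigma>0$.

Choose a $4k$-dimensional subspace $H_0\subseteq H$ on which $|bTah|\ge\sigma|h|$. Apply Lemma~\ref{lem:target}(ii) to $V=Ta(H_0)$, and let $S:=J^{-1}Ta|_{H_0}$. This operator acts between Euclidean spaces. By Lemma~\ref{lem:basic} and (F2),
\[
  \sigma_{3k}(S)\le2\,\sn_{3k}(S)\le4\,\sn_k(J^{-1})\,\sn_k(T)\,\sn_k(a)\lesssim k^{-1/2}\omega(k).
\]
There is a $k$-dimensional subspace of $H_0$ on which $S$ has norm at most $\sigma_{3k}(S)$. Let $P$ be the orthogonal projection of $H$ onto it. Then $TaP=JSP$, and therefore $\nn(TaP)\lesssim k^{\alpha-1/2}\omega(k)$. With $U$ ranging over the orthogonal group, we obtain
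\[
  k\sigma\le\|bTaP\|_{S_1}=\max_U\tr(b\,TaPU)\le\nn(TaP)\lesssim k^{\alpha-1/2}\omega(k).
\]
This proves \eqref{eq:sing}.

\smallskip
\emph{Step 2 (Dyadic pieces).} The order of $\omega$ exceeds $1/2+\alpha$. Hence $x\mapsto x^{\alpha-3/2}\omega(x)$ is a rate of order larger than $2$; this is the source of the threshold. Apply Proposition~\ref{prop:lewis} with $k=2^j$, use (F3), and rescale the two factors. For each $j\in\N_0$ we obtain an operator $R_j=v^{(j)}u^{(j)}$ with $\rank(T-R_j)<2^j$ and
\begin{equation}\label{eq:pieces}
  \ell\bigl((u^{(j)})^*\bigr)\lesssim K(Y)\,2^{j/2}\omega_1(2^j),
  \qquad
  \nn\bigl(v^{(j)}\bigr)\lesssim2^{j\alpha}\omega_2(2^j).
\end{equation}
In particular, $R_0=T$. For $2^j>N$ we take both factors to be zero.

Then $T$ is the finite sum of the operators $T_j:=R_j-R_{j+1}$, and $\rank T_j\le3\cdot2^j$. The operator $T_j$ factors through $H\oplus H$ by means of
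\[
  y\mapsto(u^{(j)}y,\,u^{(j+1)}y)\qquad\text{and}\qquad(h,h')\mapsto v^{(j)}h-v^{(j+1)}h'.
\]
After compression, $T_j=v_ju_j$ factors through a Euclidean space $H_j$ with $\dim H_j\le3\cdot2^j$, and $u_j,v_j$ again satisfy the bounds \eqref{eq:pieces}.

\smallskip
\emph{Step 3 (Summation).} Choose $\beta$ strictly between $\alpha$ and the order of $\omega_2$. For $0\le m\le2^j$, (F2) and Lemma~\ref{lem:target}(i) give
\[
  c_m(u_j)\lesssim K(Y)\,\omega_1(2^j)\Bigl(\frac{2^j}{m+1}\Bigr)^{1/2},
  \qquad
  \rn_m(v_j)\lesssim\omega_2(2^j)\Bigl(\frac{2^j}{m+1}\Bigr)^{\beta}.
\]
On the orthogonal sum of the spaces $H_j$, define $uy:=(u_jy)_j$ and $v((h_j)_j):=\sum_jv_jh_j$. Then $T=vu$, and Lemma~\ref{lem:sum} shows that $\|u\|_{c,\omega_1}\lesssim K(Y)$ and $\|v\|_{\rn,\omega_2}\lesssim1$.
\end{proof}

\section{Arbitrary spaces and application to convex sets}\label{sec:general}

The unit ball of $Y$ will be an arbitrary symmetric convex set, so the factor $K(Y)$ has to be removed. The same applies to the dependence on $K(X)$ in setting~(A). We do this in Section~\ref{sub:remove}, by interpolating with the Euclidean norm that comes from a nearly optimal factorization. Sections~\ref{sub:proofmain} and~\ref{sub:prooffactor} then pass to infinite dimensions.

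\subsection{Removing the $K$-convexity constants}\label{sub:remove}

\begin{proposition}\label{prop:general}
Let $T:Y\to X$ be an invertible operator between finite-dimensional spaces. In each of the settings \textup{(A)}, \textup{(B)}, and \textup{(C)},
\[
  \fac(T)\lesssim\|T\|_{\sn,\omega}.
\]
The constant is independent of $Y$ and $X$. In setting \textup{(A)}, it is also independent of $\kappa$.
\end{proposition}

\begin{proof}
Assume $\|T\|_{\sn,\omega}=1$. Let $A>\fac(T)$, and choose a factorization $T=vu$ with $\|u\|_{c,\omega_1}\|v\|_{\rn,\omega_2}\le A$. After compression, $u$ and $v$ are invertible.

\smallskip
\emph{Step 1 (The domain).} In this step, constants may still depend on $\kappa$. Normalize so that $\|v\|_{\rn,\omega_2}=1$. Choose $\theta\in(0,1)$ so that $\omega_1^{1-\theta}$ still has order larger than $1/2$. Apply (F5) to $Y$ with the Euclidean norm $y\mapsto|uy|$. Let $\iota:Y\to Y_\theta$ be the identity, and let $T_\theta:Y_\theta\to X$ be the same linear map as $T$. The norm inequality in (F5) gives
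\begin{equation}\label{eq:iota}
  c_n(\iota)\lesssim c_n(u)^\theta\le A^\theta\omega_1(n+1)^\theta.
\end{equation}
The inclusion in (F5) gives $TB_{Y_\theta}\subseteq C_\theta(\lambda^\theta\,TB_Y+\lambda^{\theta-1}\,vB_H)$. Also $\sn_n(v)\lesssim\omega_2(n+1)$, by \eqref{eq:carl} or by the definition of $\rn$. Taking $\lambda=1/\omega_1(n+1)$ and using Lemma~\ref{lem:basic}(a),(b), we get
\[
  \sn_{2n}(T_\theta)\lesssim\lambda^\theta\omega(n+1)+\lambda^{\theta-1}\omega_2(n+1)
  =2\,\omega_1(n+1)^{1-\theta}\omega_2(n+1).
\]
This bound does not involve $A$.

Since $K(Y_\theta)\le C_\theta$, Proposition~\ref{prop:Kconvex}, applied with the rates $\omega_1^{1-\theta}$ and $\omega_2$, gives $T_\theta=v'u'$ with
\[
  c_n(u')\lesssim\omega_1(n+1)^{1-\theta}\qquad\text{and}\qquad\rn_n(v')\lesssim\omega_2(n+1).
\]
Now $T=v'(u'\iota)$, and $c_{2n}(u'\iota)\lesssim A^\theta\omega_1(n+1)$ by \eqref{eq:iota}. Hence $\fac(T)\lesssim A^\theta$. Letting $A\downarrow\fac(T)$ gives $\fac(T)\lesssim\fac(T)^\theta$. Since $\fac(T)$ is finite, it follows that $\fac(T)\lesssim1$. This settles (B) and (C).

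\smallskip
\emph{Step 2 (The target, in setting (A)).} This time, normalize so that $\|u\|_{c,\omega_1}=1$. Choose $\theta\in(0,1)$ so that $\omega_2^{1-\theta}$ has order larger than $1/2$. Apply (F5) to $X$ with the Euclidean norm $x\mapsto|v^{-1}x|$. Let $\iota:X_\theta\to X$ be the identity, and let $T_\theta:Y\to X_\theta$ be the same linear map as $T$. The inclusion in (F5), with $\lambda=A\,\omega_2(n+1)$, gives
\[
  d_n(\iota)\lesssim\lambda^\theta+\lambda^{\theta-1}d_n(v)\le2A^\theta\omega_2(n+1)^\theta.
\]
Since $v^{-1}T=u$, the norm inequality in (F5), together with \eqref{eq:interp} and \eqref{eq:carl}, gives
\[
  \sn_{2n}(T_\theta)\lesssim\sn_n(T)^{1-\theta}\sn_n(u)^\theta\lesssim\omega_1(n+1)\,\omega_2(n+1)^{1-\theta}.
\]

Apply Step~1 to $T_\theta$, with $\kappa=C_\theta$ and the rates $\omega_1$ and $\omega_2^{1-\theta}$. We obtain $T_\theta=v'u'$ with $c_n(u')\lesssim\omega_1(n+1)$ and $d_n(v')\lesssim\omega_2(n+1)^{1-\theta}$. Then $T=(\iota v')u'$ and $d_{2n}(\iota v')\lesssim A^\theta\omega_2(n+1)$. So $\fac(T)\lesssim A^\theta$, now with a constant independent of $K(X)$. We conclude as in Step~1.
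\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sub:proofmain}

Use setting (B) if $q\le2$, setting (C) if $2<q<\infty$, and setting (A) if $q=\infty$. In each case $\tau_q=1/2+\alpha$. Let $\sn,\sn'\in\{e,\delta\}$, and let $\omega$ be a rate of order $t>\tau_q$. We show that
\begin{equation}\label{eq:goal}
  \|\SC\|_{\sn',\omega}\lesssim\|\SC\|_{\sn,\omega}.
\end{equation}
The theorem follows by taking $\omega(x)=\max\{(n/x)^t,(n/x)^{t'}\}$, which satisfies \eqref{eq:rate} with $C_0=1$ and has $\omega(n)=1$.

We may assume that $\SC$ has more than one point. Choose $\nu\in(0,1)$ with $\nu t>1/2$ and $(1-\nu)t>\alpha$, and put $\omega_1=\omega^\nu$ and $\omega_2=\omega^{1-\nu}$. The set $K:=\SC-\SC$ is compact, convex, and symmetric. Given $\eps>0$, choose a non-zero symmetric polytope $K_\eps\subseteq K$ with $K\subseteq K_\eps+\eps B_X$. Let $V\subseteq X$ be its linear span, let $Y$ be the same vector space with unit ball $K_\eps$, and let $T:Y\to V$ be the identity.

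By Lemma~\ref{lem:basic}, we have $\sn_{2m}(T)\le2\,\sn_{2m}(K)\le4\,\sn_m(\SC)$. So Proposition~\ref{prop:general} gives $\fac(T)\lesssim\|\SC\|_{\sn,\omega}$. For any factorization $T=vu$ we have $\sn'_{2m}(T)\le\sn'_m(v)\,\sn'_m(u)$. Together with \eqref{eq:carl}, this shows $\|T\|_{\sn',\omega}\lesssim\fac(T)$. Finally, $\SC$ lies in a translate of $K$, so
\[
  \sn'_m(\SC)\le\sn'_m(T)+\eps\lesssim\|\SC\|_{\sn,\omega}\,\omega(m+1)+\eps.
\]
The constants do not depend on $\eps$. Letting $\eps\downarrow0$ proves \eqref{eq:goal}.\qed

\subsection{Proof of Theorem~\ref{thm:factor}}\label{sub:prooffactor}

\emph{Step 1 ((i) implies (ii)).} Let $Z\subseteq Y$ be a finite-dimensional subspace. The induced invertible operator $Z/(Z\cap\ker T)\to T(Z)$ has entropy numbers at most $2e_n(T)$. By Proposition~\ref{prop:general} in setting (A), we can write $T|_Z=v_Zu_Z$ through a Euclidean space $H_Z$, where
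\[
  c_n(u_Z)<C\omega_1(n+1)\qquad\text{and}\qquad c_n(v_Z^*)=d_n(v_Z)<C\omega_2(n+1)
\]
for all $n\in\N_0$. The constant $C$ is independent of $Z$.

Fix an ultrafilter that refines the order filter on the set of these subspaces. Let $\widetilde H$ be the corresponding ultraproduct of the spaces $H_Z$, which is a Hilbert space. Define bounded linear operators
\[
  u:Y\to\widetilde H,\quad uy=(u_Zy)_Z,
  \qquad\qquad
  w:X^*\to\widetilde H,\quad w\varphi=(v_Z^*\varphi)_Z,
\]
where $u_Zy:=0$ for $y\notin Z$. Then $\langle uy,w\varphi\rangle=\varphi(Ty)$.

The bounds on the Gelfand numbers pass to the limit. To see this, suppose an operator $S$ has norm at most $\eps$ on a closed subspace $Z_0$ of codimension at most $n$. An Auerbach basis of the quotient by $Z_0$ gives functionals $f_1,\dots,f_n$ of norm at most $1$ with $\dist(z,Z_0)\le\sum_i|f_i(z)|$. Hence
\[
  \|Sz\|\le\eps\|z\|+(\eps+\|S\|)\sum_{i=1}^n|f_i(z)|.
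\]
Apply this to $u_Z$, extending the functionals to $Y$ by the Hahn--Banach theorem, and to $v_Z^*$. Take weak$^*$ limits of the functionals along the ultrafilter, and restrict to the common kernel of the limits. This gives $c_n(u)\le C\omega_1(n+1)$ and $c_n(w)\le C\omega_2(n+1)$.

Let $H$ be the closure of $u(Y)$. Since $\|Ty\|\le\|w\|\,\|uy\|$, the formula $v(uy):=Ty$ defines a bounded operator $v:H\to X$, and $v^*=P_Hw$. Thus $c_n(v^*)\to0$, so $v$ is compact. By (F1), we have $d_n(v)=c_n(v^*)\le C\omega_2(n+1)$.

\smallskip
\emph{Step 2 (The remaining implications).} Suppose (ii) holds. Then (i) follows from $e_{2n}(T)\le e_n(v)e_n(u)$ and Carl's inequality. The same argument for $T^*=u^*v^*$ gives (iii), because $d_n(u^*)=c_n(u)$ and $c_n(v^*)=d_n(v)$.

We have now shown that (i) implies (iii) for every operator. If $T$ satisfies (iii), we apply this to $T^*$ and obtain $e_n(T)\le2e_n(T^{**})=\CalO(\omega(n))$.\qed

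\appendix

\section{Postponed proofs from the introduction}\label{app:intro}

\subsection{Proof of Corollary~\ref{cor:orders}}\label{app:orders}

Let $(x_n)$ and $(y_n)$ be the sequences $(e_{n-1}(\SC))$ and $(\delta_{n-1}(\SC))$, in either order. Let $C_0,t,t'$ belong to $\omega$, and choose $\eps>0$ with $t-\eps>\tau_q$. We use Theorem~\ref{thm:main} with the exponents $t-\eps$ and $t'+\eps$. By \eqref{eq:rate},
\[
  \min\bigl\{(k/n)^{t-\eps},(k/n)^{t'+\eps}\bigr\}\,\omega(k)\le C_0\min\{k/n,n/k\}^{\eps}\,\omega(n).
\]
This proves (i).

Now suppose $y_k\le B\omega(k)$ for all $k$, and let $L,m\in\N$. Take $n=Lm$, and split the supremum in the theorem according to whether $m\le k\le L^2m$. This gives
\begin{equation}\label{eq:split}
  x_{Lm}\le C\bigl(L^{t}y_m+C_0BL^{-\eps}\omega(Lm)\bigr).
\end{equation}
If $x_n\asymp\omega(n)$, then such a $B$ exists by (i). For a large fixed $L$, the last term in \eqref{eq:split} can be absorbed into the left-hand side. Hence $y_m/\omega(m)$ is bounded away from zero, which proves (ii).

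For (iii), suppose $x_n=n^{-r+o(1)}$ with $r>\tau_q$, and fix $\eps>0$ with $r-2\eps>\tau_q$. Let $0<\gamma<\eps$ and $\omega(x)=x^{-r+\gamma}$. By (i), we have $y_n=\CalO(n^{-r+\gamma})$. Use \eqref{eq:split} with $L=\lceil m^{\sqrt\gamma}\rceil$. If $\gamma$ is so small that $\gamma(1+\sqrt\gamma)<\eps\sqrt\gamma$, the last term is $o(x_{Lm})$. Hence $y_m\ge m^{-r-2r\sqrt\gamma-o(1)}$. Letting $\gamma\downarrow0$ gives $y_n=n^{-r+o(1)}$.

So the topological and Minkowski dimensions both exist and agree. Their equality with the Hausdorff dimension is the result of \cite{MRV} quoted in Section~\ref{sub:related}.\qed

\subsection{Proof of Proposition~\ref{prop:sharp}}\label{app:sharp}

Let $r=\max\{q,2\}$, so that $\tau_q=1-1/r$. The space $L^q([0,1])$ contains an isometric copy of $\ell^r$. For $q\ge2$ use disjointly supported functions, and for $q<2$ use independent Gaussian variables.

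Choose a non-increasing null sequence $(\lambda_i)$ in $(0,1]$ with $\lambda_{2^n+1}\ge2\eps_n$ for all large $n$. Put
\[
  \SC:=\Bigl\{x\in\ell^r:\sum_i|x_i|/\lambda_i\le1\Bigr\}.
\]
This set is compact, symmetric, and convex. It contains $\lambda_i$ times the $i$-th unit vector, for each $i$. The first $2^n+1$ of these points have mutual distances at least $\lambda_{2^n+1}$, so $e_n(\SC)\ge\eps_n$ for all large $n$.

Fix $n\in\N$, and define $S$ by soft thresholding, $(Sx)_i=\operatorname{sign}(x_i)\max\{|x_i|-1/n,0\}$. For $x\in\SC$ we have $\|x\|_1\le1$ and $|x_i-(Sx)_i|\le\min\{|x_i|,1/n\}$. Hence $\|x-Sx\|_r\le n^{-(1-1/r)}$. The vector $Sx$ has at most $n$ non-zero entries, all in the finite set $I=\{i:\lambda_i>1/n\}$. Define a continuous encoder by
\[
  E(x):=\Bigl(\sum_{i\in I}i^{\,l}\,(Sx)_i\Bigr)_{l=0}^{2n-1}\in\R^{2n}.
\]
Vandermonde matrices are invertible, so $E(x)=E(x')$ implies $Sx=Sx'$. Lemma~\ref{lem:basic}(d) now gives $\delta_{2n}(\SC)\le2n^{-\tau_q}$.\qed

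\subsection{Proof of Theorem~\ref{thm:phase}}\label{app:phase}

(i) Choose continuous codecs with errors at most $\delta_n(\SC)+2^{-n}$. Apply Corollary~\ref{cor:orders}(i) with $\omega(x)=x^{-t}$ for $\tau_q<t<t^*$.

\smallskip
(ii) The set in question is a countable union of closed sets of the form
\[
  F=\bigl\{x\in\SC:\|x-D_n(E_n(x))\|\le m\,n^{-t}\text{ for all }n\in\N\bigr\},
\]
with $m\in\N$ and rational $t>t^*$. Suppose that $F$ has an interior point $x_0$ relative to $\SC$. As $\SC$ is convex and bounded, $F$ contains $x_0+\lambda(\SC-x_0)$ for some $\lambda>0$. Then $\delta_n(\SC)\le m\,n^{-t}/\lambda$. Corollary~\ref{cor:orders}(i) gives $e_n(\SC)=\CalO(n^{-t})$, which contradicts $t>t^*$. So each $F$ is nowhere dense in $\SC$.

\smallskip
(iii) Fix $n$, and partition $\SC$ into finitely many Borel sets of diameter at most $2^{-n}$. By inner regularity, there are disjoint non-empty compact sets $K_1,\dots,K_l$, each contained in one of the pieces, with total measure at least $1-2^{-n}$. By Tietze's theorem, there is a continuous $E:\SC\to\R$ with $E=i$ on $K_i$. Let $D:\R\to X$ be piecewise linear and continuous with $D(i)\in K_i$.

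This codec needs only one of the $n$ available parameters, and its error on $\bigcup_iK_i$ is at most $2^{-n}$. By the Borel--Cantelli lemma, almost every $x$ has error at most $2^{-n}$ for all large $n$.\qed

\subsection{Proof of Corollary~\ref{cor:dual}}\label{app:dual}

Let $T\ne0$ and $(e_n(T))\in\ell^p$. Choose $1<t<1/p<t'$, and put
\[
  \omega(x):=\sum_{j\ge0}e_{2^j-1}(T)\,\min\bigl\{(2^j/x)^t,(2^j/x)^{t'}\bigr\}.
\]
The series converges, since $e_n(T)=\CalO(n^{-1/p})$. It defines a rate of order $t$, and $e_n(T)=\CalO(\omega(n))$. Since $p<1$ and $tp<1<t'p$,
\[
  \sum_{n\in\N}\omega(n)^p\lesssim\sum_{j\ge0}2^j\,e_{2^j-1}(T)^p<\infty.
\]
Theorem~\ref{thm:factor} gives $e_n(T^*)=\CalO(\omega(n))$, so $(e_n(T^*))\in\ell^p$. The converse is proved in the same way.\qed

\section{Standard technical lemmas}\label{app:standard}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
We use approximate selections. Let $K_0$ be a compact subset of a normed space, and let $L$ be a linear map into that space. Let $Q$ be a convex set with $\dist(x,LQ)<\eps$ for all $x\in K_0$. Then there is a continuous map
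\[
  \pi:K_0\to Q\qquad\text{with}\qquad\|x-L\pi(x)\|<\eps\quad\text{for all }x\in K_0.
\]
Indeed, cover $K_0$ by finitely many open $\eps$-balls with centers $Lz_i$, where $z_i\in Q$. Put $\pi=\sum_i\phi_iz_i$ for a subordinate partition of unity $(\phi_i)$.

(a), (b) Compose an approximate selection $K\to K'$ with a codec for $K'$. For (b), compose an approximate selection $K+K'\to K\times K'$ with the product of two codecs, and add the outputs.

(c) Let $(E,D)$ be a codec for $K$ with error less than $r$. Let $(E',D')$ be a codec for $SB_X$ with error less than $r'$. Let $\pi:SK\to K$ be a selection with accuracy $\eps$. Given $z\in SK$, put $x=\pi(z)$, and encode $z$ by
\[
  \xi=E(x)\qquad\text{and}\qquad\xi'=E'\bigl(S(x-D(\xi))/r\bigr).
\]
The decoder $(\xi,\xi')\mapsto SD(\xi)+rD'(\xi')$ has error at most $\eps+rr'$.

(d) The second inequality is the triangle inequality. For $\sn=e$, the first follows by choosing a point in each non-empty fiber. For $\sn=\delta$, suppose that $\sup\{\|x-x'\|:E(x)=E(x')\}<r$. By compactness, there is $\eps>0$ such that $|E(x)-E(x')|<\eps$ implies $\|x-x'\|<r$. Cover $E(K)$ by finitely many open $\eps$-balls with centers $E(x_i)$. Take a subordinate partition of unity on $E(K)$, and extend its members $\phi_i$ continuously to $\R^n$. The decoder $D=\sum_i\phi_ix_i$ has error at most $r$.

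(e) The first inequality follows from (a), with $K'$ a large ball in a subspace of dimension at most $n$. For the second, let $Y_0$ be the kernel of a linear map $R:Y\to\R^n$, and let $\pi:TB_Y\to B_Y$ be a selection with accuracy $\eps$. The fibers of $R\circ\pi$ have diameter at most $2\eps+2\|T|_{Y_0}\|$. Now use (d).

(f) The image of the unit ball under $M$ contains an $(n+1)$-dimensional Euclidean ball of radius $\sigma_n(M)$. By the Borsuk--Ulam theorem, every continuous encoder into $\R^n$ identifies two antipodal points of its boundary. Hence $\sigma_n(M)\le\delta_n(M)$. Comparing volumes gives $\sigma_n(M)^{n+1}\le2^ne_n(M)^{n+1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sum}]
If $\rank S'\le N$ and $l\in\N_0$, then
\[
  \rn_{m+lN}(S')\le6\cdot2^{-l}\,\rn_m(S').
\]
For $\rn\ne e$, the left-hand side vanishes when $l\ge1$. For $\rn=e$, restrict the target to the range of $S'$, and use the volumetric bound $e_{lN}(\mathrm{id})\le3\cdot2^{-l}$ on that space.

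Fix $i\in\N_0$ and an integer $L>t'$. For $j\le i$, put $m_j=2^j+3\cdot2^jL(i-j)$. Then
\[
  \rn_{m_j}(S_j)\lesssim2^{-L(i-j)}\omega(2^j)\lesssim2^{-(L-t')(i-j)}\omega(2^i).
\]
For $j>i$, put $m_j=\lfloor2^i/(j-i)^2\rfloor$. Then
\[
  \rn_{m_j}(S_j)\lesssim2^{-(t-\beta)(j-i)}(j-i)^{2\beta}\,\omega(2^i).
\]
We have $\sum_jm_j\le C2^i$ for an integer $C$ depending only on $L$. Additivity therefore gives $\rn_{C2^i}(S)\lesssim\omega(2^i)$. Moreover, $\|S\|\le\sum_j2^{j\beta}\omega(2^j)\lesssim\omega(1)$. The claim follows from monotonicity and \eqref{eq:rate}.
\end{proof}

\end{document}
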